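\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,width=6in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathtt{Q}}
\numberwithin{equation}{section}

\begin{document}

\title[Interior of nonlinear images of Cantor sets]{Interior of nonlinear images of self-similar Cantor sets of dimension greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\R^n$ be a self-similar set with finite rotation group which has dimension greater than $1$ and does not lie in a hyperplane. We show that $H(K)$ contains an interval for every $C^3$ function $H$ satisfying an explicit curvature condition, and that the interval survives small $C^1$ perturbations of $H$. The bound $1$ cannot be lowered, and no thickness, separation or genericity is assumed. In particular, every pinned distance set of $K$ contains an interval, and so does the $m$-fold product $F\cdots F$, $m\ge2$, of any self-similar set $F\subset\R$ of dimension greater than $1/m$.
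\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background.}
When does a smooth function map a Cantor set onto a set containing an interval? Simon and Taylor \cite{ST} proved that $H(K_1,K_2)$ has interior if $H$ has non-vanishing partial derivatives and the Newhouse thicknesses of $K_1,K_2\subset\R$ have product greater than $1$. Jung and Lai \cite{JL} showed that an arbitrary Cantor set $K_1$ has a companion $K_2$ for which such images have interior, robustly under perturbation; their companion has positive Lebesgue measure. Both results ask for much more than the obvious necessary condition, which is that $K=K_1\times K_2$ have dimension at least $1$. Throughout, $\dim$ is Hausdorff dimension.

Dimension alone does not suffice for linear maps. The set $F$ of numbers in $[0,1]$ whose base $M$ digits are all less than $M/4$ has dimension close to $1$ when $M$ is large, yet $F+F$ is null. Curvature is expected to destroy such resonances, which leads to the following question.

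\medskip

{\bf (Qu):} Let $K\subset\R^n$ be self-similar with $\dim K>1$, and let $H:\R^n\to\R$ be nonlinear. Must $H(K)$ contain an interval?

\medskip

The weaker conclusion $\dim H(K)=1$ is known in many cases \cite{HS,O,Bar}. Much less is known about measure and interior, as two examples show.

For products, Athreya, Reznick and Tyson \cite{ART} found intervals in $C\cdot C$, where $C$ is the middle-third set. For a general self-similar $F\subset\R$, Banaji and Yu \cite{BY} proved that $F\cdot F$ has positive measure if $\dim F>0.765\ldots$, and that $F\cdot F\cdot F$ has interior if $\dim F>0.850\ldots$. The necessary bounds are $1/2$ and $1/3$.

For distances, write $\Delta_q(K)=\{|p-q|:p\in K\}$. Falconer's conjecture, which gives positive measure for the full distance set above dimension $n/2$, was recently proved in \cite{OAI}. Liu \cite{Liu} obtained pinned distance sets of positive measure for regular planar sets of dimension greater than $1$. Intervals require more. The classical thresholds are $(n+1)/2$ for the full distance set \cite{MS} and $(n+2)/2$ for some pin \cite{PSc}, and the latter was improved to $7/4$ in the plane in \cite{BFOP}.

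For sums, Moreira and Yoccoz \cite{MY} obtained intervals under the sharp dimension condition for generic nonlinear dynamically defined Cantor sets. Their perturbations leave the self-similar class. For absolute continuity of linear images of self-similar measures, see \cite{So,SS} and the recent papers \cite{ARW,JS}.

\subsection{Main contribution of this paper.}
A self-similar set $K\subset\R^n$ is the attractor of finitely many contractions $f_i(p)=r_iO_ip+t_i$, with $0<r_i<1$ and $O_i$ orthogonal. We impose no separation condition. We say that $K$ has {\bf finite rotation group} if the $O_i$ generate a finite group, as is always the case on the line.

Let $n\ge2$ and let $H$ be a real $C^3$ function near $p^*$ with $\nabla H(p^*)\ne0$. Its Gauss map is $G=\nabla H/|\nabla H|$. We call $H$ {\bf curved at $p^*$} if
\begin{enumerate}
\item $DG(p^*)$ has rank $n-1$, so that near $p^*$ the kernel of $DG(p)$ is spanned by a $C^1$ unit vector field $\mathbf n(p)$; and
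\item $D\mathbf n(p^*)\ne0$.
\end{enumerate}
Condition (1) holds if the level set through $p^*$ has non-zero Gaussian curvature. Condition (2) rules out level sets that are translates of each other in a fixed direction. For homogeneous functions $\mathbf n$ is radial, so (2) follows from (1). Our main theorem answers {\bf (Qu)} for finite rotation groups and curved functions.

\begin{theorem}\label{main}
Let $K\subset\R^n$ be a self-similar set with finite rotation group, not contained in a hyperplane, with $\dim K>1$. Let $H$ be curved at a point $p^*\in K$ and defined on an open set $\Omega\ni p^*$. Then there is $\eta>0$ such that
$$
\Bigg(\bigcap_{\|\widetilde H-H\|_{C^1(\Omega)}<\eta}\widetilde H(K\cap\Omega)\Bigg)^{\circ}\ne\varnothing .
$$
\end{theorem}

The dimension bound is optimal, since $H(K)$ is null when $\dim K<1$. The two examples above now have sharp answers.

\begin{corollary}\label{cor-prod}
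Let $F\subset\R$ be any self-similar set, let $m,d\ge2$ be integers, and suppose that $\dim F>1/m$. Then
$$
\{x_1x_2\cdots x_m:x_i\in F\}\qquad\text{and}\qquad\{x_1^d+\dots+x_m^d:x_i\in F\}
$$
have non-empty interior. If $\dim F>1/2$, so does $\{x/y:x,y\in F,\ y\ne0\}$.
\end{corollary}

\begin{corollary}\label{cor-dist}
Let $K\subset\R^n$ be a self-similar set with finite rotation group and $\dim K>1$. Then $\Delta_q(K)$ has non-empty interior for every $q\in\R^n$.
\end{corollary}

For instance, let $C_a$ be the attractor of $x\mapsto ax$ and $x\mapsto ax+1-a$. Thickness arguments for $C_a\cdot C_a$ and $\Delta_q(C_a\times C_a)$ stop at $a=1/3$. Both sets contain intervals for all $a>1/4$, and both are null for $a<1/4$.

\medskip

Here is the idea of the proof. It suffices to find one point of $K$ at which $\nabla H$ is a {\it covering} direction. This is a finite open condition, of the kind used for blenders \cite{BD} and recurrent sets \cite{MY}. We show that, among directions with exponential separation, the non-covering ones form a set of dimension less than $1$ (Theorem \ref{linear}). The directions $G(p)$, $p\in K$, are too numerous to fit in such a set.

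The difficulty is that an interval requires control of {\it every} fibre of a projection, whereas transversality controls almost every fibre. We split the digits of $K$ into two groups, $K=K'+K''$, as in \cite{SS}, with $\dim K'>1$. Suppose that each direction in a set of dimension close to $1$ has a bad fibre. Translating these fibres by $K''$ gives a family of hyperplanes of dimension {\it greater} than $1$ which is bad for $K'$. Our main tool, Proposition \ref{incidence}, shows that there is no such family if the slices of $K'$ branch in all directions at most scales. The required branching comes from theorems of Shmerkin \cite{Sh} and Corso and Shmerkin \cite{CS}.

The gain of a small factor at each scale in Proposition \ref{incidence} is in the spirit of Dolgopyat's method as used by Dyatlov and Jin \cite{DJ}. Non-concentration near hyperplanes at most scales appears in Khalil \cite{Kh}. The principle that branching at all scales can replace large dimension also underlies the projection theorems of Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}.

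\medskip

Section 2 introduces covering directions, and Section 3 bounds the mass of slabs and tubes. Section 4 proves the incidence estimate. The main theorems are proved in Section 5. Section 6 contains the applications and describes the cases of {\bf (Qu)} that our method leaves open.

\section{Covering directions}

\begin{definition}
A {\bf standard Cantor set} is a set
$$
K=\Big\{\sum_{j\ge0}\lambda^ja_j:a_j\in\A\Big\},
$$
where $0<\lambda<1$, the finite set $\A\subset\R^n$ is not contained in a hyperplane, and the sets $a+\lambda K$, $a\in\A$, are disjoint. Its {\bf natural measure} $\mu$ is the law of the sum when the $a_j$ are independent and uniform on $\A$.
\end{definition}

The dimension of $K$ is $s=\log|\A|/\log(1/\lambda)$. For $w\in\A^m$ we write $a_w=\sum_{j<m}\lambda^jw_j$, and we call $K_w=a_w+\lambda^mK$ a cylinder of level $m$. Distinct $w,w'\in\A^m$ satisfy $|a_w-a_{w'}|\ge c\lambda^m$ for a constant $c>0$. After a translation and a dilation we may, and do, assume that $\A\subset[0,(1-\lambda)/2]^n$. Then all subsums of the series lie in $\Q=[0,1/2]^n$.

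The following reduction is a variant of one in \cite{PSh}.

\begin{lemma}\label{reduction}
Let $K\subset\R^n$, $n\ge1$, be self-similar with finite rotation group and not contained in a hyperplane, and let $\epsilon>0$. There is a standard Cantor set $K_0$ with $\dim K_0>\dim K-\epsilon$ such that every non-empty relatively open subset of $K$ contains a homothetic copy of $K_0$.
\end{lemma}

\begin{proof}
For a word $w$, let $f_w$ be the corresponding composition of the maps $f_i$. Call $w$ straight if the orthogonal part of $f_w$ is the identity. Every word becomes straight after a boundedly long word is appended.

Choose straight words $u_0,\dots,u_n$ such that no hyperplane meets all of the sets $f_{u_i}(K)$. These sets are then disjoint. Let $\tilde u_i$ be $u_i$ followed by the other $u_j$, so that all $\tilde u_i$ have the same ratio.

For small $\delta$ there are at least $\delta^{-\dim K+\epsilon/3}$ straight words $w$, with ratios comparable to $\delta$, for which the sets $f_w(K)$ are disjoint. The ratio of $w$ depends only on how often each letter occurs, so it takes at most $\log^C(1/\delta)$ values. Let $\mathcal W$ be the largest class with a common ratio. The attractor $K_0$ of the maps $f_{\tilde u_iw}$, $0\le i\le n$, $w\in\mathcal W$, is standard, and it has the required dimension when $\delta$ is small. Its images under long straight words give the copies.
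\end{proof}

\begin{definition}
Let $K$ be standard and let $\ell\in\R^n\setminus\{0\}$.
\begin{enumerate}
\item $\ell$ is {\bf separated} if there is $R$ such that $|\ell\cdot(a_w-a_{w'})|\ge\lambda^{Rm}$ for all large $m$ and all distinct $w,w'\in\A^m$.
\item $\ell$ is {\bf covering} if there are $m\ge1$ and a non-degenerate compact interval $I$ such that
\begin{equation}\label{cover}
I\subset\bigcup_{w\in\A^m}(\ell\cdot a_w+\lambda^mI^{\circ}).
\end{equation}
\end{enumerate}
\end{definition}

Both properties depend only on the direction of $\ell$, and the covering directions form an open set.

\begin{lemma}[Covering lemma]\label{blender}
Suppose that \eqref{cover} holds. There is $\eta>0$ such that $g(0)+I\subset g(K)$ for every $C^1$ function $g$ on $\Q$ with $\|\nabla g-\ell\|_\infty\le\eta$.
\end{lemma}

\begin{proof}
By compactness there is $\delta>0$ such that, for each $y\in I$, some $w\in\A^m$ places $\lambda^{-m}(y-\ell\cdot a_w)$ at distance at least $\delta$ from $\R\setminus I$. Let $x\in g(0)+I$ and $c_0=0$. Suppose that $c_j$ has been chosen with $x_j=\lambda^{-jm}(x-g(c_j))\in I$. Take $w$ as above for $y=x_j$, and put $c_{j+1}=c_j+\lambda^{jm}a_w$. Then
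$$
|x_{j+1}-\lambda^{-m}(x_j-\ell\cdot a_w)|\le\sqrt n\,\eta\lambda^{-m}.
$$
Hence $x_{j+1}\in I$ if $\eta<\delta\lambda^m/\sqrt n$. The points $c_j$ converge to some $p\in K$ with $g(p)=x$.
\end{proof}

Theorem \ref{main} will be deduced from the following statement about linear maps.

\begin{theorem}\label{linear}
Let $K\subset\R^n$, $n\ge2$, be a standard Cantor set of dimension $s>1$. The set of $\ell\in S^{n-1}$ that are separated but not covering has Hausdorff dimension at most $\max\{0,2-s\}$.
\end{theorem}

\section{Mass of slabs and tubes}

We write $g\mu$ for the image of $\mu$ under $g$. A measure has {\bf exponent} $\beta$, with constant $C$, if it gives mass at most $Cr^\beta$ to every ball of radius $r$. In this section $\mu$ is the natural measure of a standard Cantor set of dimension $s$. The first lemma is a form of the semicontinuity principle of \cite{HS}.

\begin{lemma}\label{tubes}
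\begin{enumerate}
\item There are $\kappa\in(0,1)$ and $\eta,C>0$ such that $g\mu$ has exponent $\kappa$ with constant $C$ whenever $g:\Q\to\R$ is $C^1$ and $\|\nabla g-\ell\|_\infty\le\eta$ for some unit vector $\ell$.
\item Let $\mathcal P$ be a compact family of linear maps $\R^n\to\R^j$ such that $P\mu$ has exponent $\beta$ for every $P\in\mathcal P$, and let $0<\beta'<\beta$. There are $\eta,C>0$ such that $g\mu$ has exponent $\beta'$ with constant $C$ whenever $g:\Q\to\R^j$ is $C^1$ and $\|Dg-P\|_\infty\le\eta$ for some $P\in\mathcal P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\|Dg-P\|_\infty\le\lambda^L$. On a cylinder $K_w$ of level $iL$, the map $g$ differs by $O(\lambda^{(i+1)L})$ from an affine map with linear part $P$. Consider the $w'\in\A^L$ for which $g(K_{ww'})$ meets a given ball of radius $\lambda^{(i+1)L}$. The sets $P(K_{w'})$ all lie in one ball of radius $C_1\lambda^L$, where $C_1$ depends only on $n$ and $\|P\|$. If all balls of that radius have $P\mu$-mass at most $\vartheta$, induction on $i$ gives $g\mu(B(x,\lambda^{iL}))\le\vartheta^i$ for all $x$.

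In (1), the width of $K$ is bounded below in all directions. So for some $L$ each such ball misses the image of a cylinder of level $L$, and we take $\vartheta=1-|\A|^{-L}$. In (2), we take $\vartheta=\lambda^{\beta'L}$ with $L=L(P)$ large, and use the compactness of $\mathcal P$.
\end{proof}

We quote two results on the $L^q$ dimension
$$
D(\nu,q)=\liminf_{m\to\infty}\frac{-\log_2\sum_{Q}\nu(Q)^q}{(q-1)m},\qquad q>1,
$$
where $Q$ runs over the dyadic cubes of side $2^{-m}$. If $\nu$ has exponent $\beta$, then $D(\nu,q)\ge\beta$. Conversely, if $D(\nu,q)>\beta$, then $\nu$ has exponent $(1-1/q)\beta$.

\begin{theorem}\label{quoted}
Let $\nu$ be the equally weighted self-similar measure of the maps $x\mapsto\lambda x+b$, $b\in\mathcal B$, on $\R^j$, and put $s=\log|\mathcal B|/\log(1/\lambda)$. Assume exponential separation: for some $R$ and all large $m$, the $|\mathcal B|^m$ sums $\sum_{i<m}\lambda^ib_i$ are at mutual distance at least $\lambda^{Rm}$. Let $q>1$.
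\begin{enumerate}
\item {\rm(Shmerkin \cite[Theorem 6.2]{Sh})} If $j=1$, then $D(\nu,q)=\min\{s,1\}$.
\item {\rm(Corso--Shmerkin \cite{CS})} If $j=2$ and $D(\pi\nu,q)>D(\nu,q)-1$ for every orthogonal projection $\pi$ onto a line, then $D(\nu,q)=s$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{exponents}
Let $\ell$ be separated. Then the image of $\mu$ under $p\mapsto\ell\cdot p$ has every exponent less than $\min\{s,1\}$. If $s>1$, there is $c>0$ such that the image under $p\mapsto(\ell\cdot p,e\cdot p)$ has exponent $1+2c$ for every $e$ linearly independent of $\ell$.
\end{corollary}

\begin{proof}
For the first claim, let $q\to\infty$ in Theorem \ref{quoted}(1). The planar image $\nu$ is exponentially separated because its first coordinate is. By Lemma \ref{tubes}(1), all its projections to lines have exponent $\kappa$. Whether or not the hypothesis of Theorem \ref{quoted}(2) holds, we get $D(\nu,q)\ge\min\{s,1+\kappa\}$. Again let $q\to\infty$.
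\end{proof}

When $n=2$ the second claim is trivial, so Theorem \ref{quoted}(2) is needed only for $n\ge3$.

\section{An incidence estimate}

Put $k=n-1$. For $p=(p_0,p')\in\R\times\R^k$ and $\theta\in[0,1)^k$, write $\pi_\theta(p)=p_0+\theta\cdot p'$. We identify $(\theta,x)$ with the hyperplane $\pi_\theta^{-1}(x)$.

Fix a real even Schwartz function $\psi$ such that $\widehat\psi$ is supported in $\{1/2\le|\xi|\le2\}$ and $\sum_{j\in\Z}\widehat\psi(2^{-j}\xi)=1$ for $\xi\ne0$. Let $\chi(u)=(1+|u|)^{-2}$. For a function $f$ on $\R$ we write $f_t(u)=2^tf(2^tu)$. To a large integer $t$ we attach
$$
b=2^{\lfloor(\log_2t)/30\rfloor},\qquad L=\lfloor t/\log_2b\rfloor .
$$
Thus $b^{30}\le t<(2b)^{30}$. For $z\in[0,1)^k$, let $I_l(z)$ be the $b$-adic cube of side $b^{-l}$ containing $z$.

\begin{definition}
A set $Z\subset[0,1)^k$ is {\bf $(t,\sigma)$-flat} if one can assign to each $b$-adic cube $I$ an affine hyperplane $V_I\subset\R^k$ (a point if $k=1$) so that every $z\in Z$ satisfies
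\begin{equation}\label{captured}
\operatorname{dist}(z,V_{I_l(z)})\le2kb^{-l-1}
\end{equation}
for at least $\sigma L$ of the levels $0\le l<L$.
\end{definition}

\begin{proposition}\label{incidence}
For each $\beta\in(0,1)$ there is $\sigma>0$ such that the following holds for every $\epsilon>0$ and all $t\ge t_0(n,\beta,\epsilon)$. Let $\Theta\subset[0,1)^k$ be Borel, let $\alpha$ be a measure of mass at most $1$ on $\Theta\times\R$, and let $\nu$ be a probability measure on $[0,1)^n$. Assume that
\begin{enumerate}
\item[(a)] every ball of radius $2^{-t}$ has $\alpha$-mass at most $2^{-(1+\beta)t}$;
\item[(b)] for all $\theta\in\Theta$, $x\in\R$ and all $(t,\sigma)$-flat Borel sets $Z$,
$$
\nu\{p:|\pi_\theta(p)-x|\le2^{-t},\ p'\in Z\}\le2^{-(1+\epsilon)t}.
$$
\end{enumerate}
Then, with $\Phi=\pi_\theta(p)-x$,
$$
\Big|\iint\psi_t(\Phi)\,d\alpha\,d\nu\Big|\le t^{-8}\iint\chi_t(\Phi)\,d\alpha\,d\nu+e^{-t^{1/3}}.
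$$
\end{proposition}

\begin{proof}
Put $\rho=\beta/6$, fix an integer $A\ge301k/\rho$, and let $\sigma=\rho/(4kA)$. Set
$$
N=b^A,\qquad\gamma=t^{-1/2},\qquad R=2^tt^{10},\qquad W=t^{20}N,
$$
and let $J$ be the least integer with $N^J\ge R$. Then $N$ and $W$ are bounded by powers of $t$, and we have $N^J=2^{t+O(\log t)}$, $J\le t$ and $L\le AJ\le L+O(1)$.

\medskip
\noindent{\it Step 1. Discretization.}
Expand in base $N$, coordinate by coordinate:
$$
\lfloor R\theta\rfloor=\sum_{i=1}^Jy_iN^{i-1},\qquad p'=\sum_{l\ge1}z_lN^{-l},\qquad y_i,z_l\in\{0,\dots,N-1\}^k.
$$
Let $U=\lfloor-Rx\rfloor$ and $V=\lfloor Rp_0\rfloor$, and define
$$
\Phi_0=U+V+\sum_{l<i\le J}y_i\cdot z_l\,N^{i-1-l}\in\Z,\qquad\Phi_1=\sum_{i=1}^J\frac{y_i\cdot z_i}{N}\in[0,kJN].
$$
For each $i$, the terms of $\lfloor R\theta\rfloor\cdot p'$ with $l>i$ add up to at most $k$. Hence $2^t\Phi=t^{-10}(\Phi_0+\Phi_1)+O(t^{-9})$. If $|\Phi_0|>W$, then $|2^t\Phi|\ge t^9$. Since $\psi$ is a Schwartz function,
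\begin{equation}\label{discrete}
\psi(2^t\Phi)=\psi\big(t^{-10}(\Phi_0+\Phi_1)\big)\mathbf 1_{\{|\Phi_0|\le W\}}+O\big(t^{-9}\chi(2^t\Phi)\big).
\end{equation}
Fix an integer $w$ with $|w|\le W$ and a real $\xi$ with $1/2\le t^{10}|\xi|\le2$. Put
$$
S=\iint_{\{\Phi_0=w\}}e^{\mathrm i\xi\Phi_1}\,d\alpha\,d\nu,\qquad M_w=(\alpha\times\nu)\{\Phi_0=w\}.
$$
We will prove that
\begin{equation}\label{goal}
|S|\le C2^{-\beta\sqrt t/4}(M_w+2^{-t}).
\end{equation}
This suffices. Indeed, $|\Phi_0|\le W$ implies $|\Phi|\le W2^{-t}$, so $\sum_{|w|\le W}M_w\le4W^22^{-t}\iint\chi_t(\Phi)$. Apply Fourier inversion to the main term of \eqref{discrete}, sum over $w$, and note that $2^{-\beta\sqrt t/4}$ absorbs all powers of $t$.

\medskip
\noindent{\it Step 2. A network.}
We compute $S$ one digit at a time, as in the fast Fourier transform. For $0\le i\le J$, a {\it node} of layer $i$ is a tuple $(u;z_1,\dots,z_i;y_{i+1},\dots,y_J)$ with $u\in\Z$. For $1\le i\le J$ and every $z_i$, draw an edge
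$$
(u;z_{<i};y_i,y_{>i})\longrightarrow\Big(u+y_i\cdot\sum_{l<i}z_lN^{i-1-l};\ z_{<i},z_i;\ y_{>i}\Big).
$$
The edges between layers $i-1$ and $i$ split into disjoint complete bipartite graphs, which we call {\it blocks}. The inputs of a block are indexed by $y=y_i$ and its outputs by $z=z_i$.

Nodes of layer $0$ are {\it sources}, and nodes of layer $J$ are {\it sinks}. The mass of the source $(u;y_1,\dots,y_J)$ is the $\alpha$-measure of the hyperplanes with $U=u$ and these digits. The mass of the sink $(u;z_1,\dots,z_J)$ is the $\nu$-measure of the points with $V=w-u$ and these digits. We denote these masses by $\alpha$ and $\nu$ again. A source and a sink are joined by at most one path, and they are joined exactly when $\Phi_0=w$.

Define $F=a=\alpha$ at the sources. With $r=1/(1-\gamma)$, define on each block
$$
F(z)=\sum_yF(y)e^{\mathrm i\xi y\cdot z/N},\qquad a(z)=\Big(\sum_ya(y)^r\Big)^{1/r}.
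$$
Then $S=\sum_{\rm sinks}\nu F$.

We also define weights $B$, working backwards from $B=\nu$ at the sinks. Given $B$ on the outputs of a block, let $\pi$ be the probability measure on $[0,1)^k$ that gives the point $z/N$ mass proportional to $B(z)$. Write $\widehat\pi(\zeta)=\int e^{\mathrm i\zeta\cdot v}\,d\pi(v)$ and
$$
\Lambda=\Big(\sum_{y\in\Z^k,\ |y|_\infty<N}|\widehat\pi(\xi y)|^{1/\gamma}\Big)^{\gamma}.
$$
Give every input of the block the weight $B=\Lambda\sum_zB(z)$. (If all $B(z)$ vanish, choose $\pi$ arbitrarily.)

We use the convention $0/0=0$, noting that $a=0$ implies $F=0$. By the inequality of arithmetic and geometric means, and then H\"older's inequality,
\begin{align*}
\sum_z\pi(z/N)|F(z)|^2&\le\sum_{y,y'}|F(y)||F(y')|\,|\widehat\pi(\xi(y-y'))|\\
&\le\sum_y\frac{|F(y)|^2}{a(y)}\sum_{y'}a(y')|\widehat\pi(\xi(y-y'))|\\
&\le\Lambda\Big(\sum_ya(y)^r\Big)^{1/r}\sum_y\frac{|F(y)|^2}{a(y)}.
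\end{align*}
Therefore the sum of $B|F|^2/a$ over a layer does not increase from one layer to the next. The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
|S|^2\le\Big(\sum_{\rm sinks}\nu a\Big)\Big(\sum_{\rm sinks}\frac{\nu|F|^2}{a}\Big)\le\Big(\sum_{\rm sinks}\nu a\Big)\Big(\sum_{\rm sources}\alpha B\Big).
\end{equation}

Let $m$ be the total mass of the sources joined to a given sink. By (a), each source has mass at most $C2^{-(1+\beta)t}$. So at that sink
$$
a\le C2^{-(1+\beta)\gamma t}m^{1-\gamma}\le C2^{-\beta\gamma t}(m+2^{-t}).
$$
Since $\sum_{\rm sinks}\nu m=M_w$, we obtain
\begin{equation}\label{first}
\sum_{\rm sinks}\nu a\le C2^{-\beta\gamma t}(M_w+2^{-t}).
\end{equation}

\medskip
\noindent{\it Step 3. The factor $\Lambda$.}
Trivially $\Lambda\le N^{2k\gamma}$. For a $b$-adic cube $I$, let $\pi_I$ be $\pi$ conditioned on $I$. Call a block {\it degenerate} if there are a level $0\le l<A$ and a unit vector $e$ with
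\begin{equation}\label{degenerate}
\sum_{I\text{ of side }b^{-l}}\pi(I)\operatorname{Var}_{\pi_I}(e\cdot v)\le b^{-2l-3}.
\end{equation}
We claim that $\Lambda\le N^{\rho\gamma}$ for every other block.

Let $\zeta=\xi y$ with $|y|_\infty<N$ and $|\zeta|\ge1$. Let $l\ge0$ be least with $|\zeta|\le b^l/\sqrt k$. Then $l<A$, because $|\xi|\le2t^{-10}$, and $|\zeta|\ge b^{l-1}/\sqrt k$. On a cube $I$ of side $b^{-l}$ the phase $\zeta\cdot v$ varies by at most $1$. As $1-\cos u\ge u^2/3$ for $|u|\le1$,
$$
1-|\widehat{\pi_I}(\zeta)|\ge\tfrac12\big(1-|\widehat{\pi_I}(\zeta)|^2\big)\ge\tfrac13\operatorname{Var}_{\pi_I}(\zeta\cdot v).
$$
Averaging over $I$ and using the failure of \eqref{degenerate}, we get $|\widehat\pi(\zeta)|\le1-b^{-5}/(3k)$. Since $b^{-5}/\gamma\ge t^{1/3}$, these $y$ contribute at most $(2N)^k\exp(-t^{1/3}/(3k))\le1$ to $\Lambda^{1/\gamma}$. The number of $y$ with $|\xi y|<1$ is at most $(5t^{10})^k\le Cb^{300k}$. Hence $\Lambda^{1/\gamma}\le b^{301k}\le N^\rho$, as claimed.

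\medskip
\noindent{\it Step 4. The weight of a source.}
Fix a source with $\alpha B>0$. Its paths are indexed by $(z_1,\dots,z_J)$, and the $i$-th block on a path is indexed by the $N$-adic cube with digits $z_1,\dots,z_{i-1}$. By definition,
\begin{equation}\label{paths}
B=\sum_{\rm paths}\nu(\text{sink})\,\Lambda_1\cdots\Lambda_J .
\end{equation}
Choose a random path by selecting the output of each block according to its measure $\pi$. The probability of a path telescopes to its term in \eqref{paths} divided by $B$.

For each degenerate block, fix $l$ and $e$ as in \eqref{degenerate}. In each cube $I$ of side $b^{-l}$, take the hyperplane orthogonal to $e$ through the mean of $\pi_I$. Say that the path is {\it caught} in this block if $z_i/N$ is within $b^{-l-1}$ of the hyperplane of its cube. By Chebyshev's inequality, a path entering a degenerate block fails to be caught there with probability at most $1/b$. So, with probability at least $1/2$, the path is caught in all but at most $2J/b$ of its degenerate blocks. Call such paths {\it typical}. They account for at least half of \eqref{paths}.

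Rescale the hyperplanes of each degenerate block into the $N$-adic cube that indexes it. This assigns hyperplanes to some $b$-adic cubes of $[0,1)^k$; assign the others arbitrarily. Let $Z$ be the set of points satisfying \eqref{captured} for at least $\sigma L$ levels less than $L$. It is $(t,\sigma)$-flat. If a path is caught in its $i$-th block, then every $p'$ with the digits of the path satisfies \eqref{captured} at level $(i-1)A+l$, because $1+\sqrt k\le2k$.

Consequently, a typical path either has all its points $p'$ in $Z$, or passes through at most
$$
\sigma L+O(1)+2J/b\le2\sigma AJ
$$
degenerate blocks. Take a hyperplane $(\theta,x)\in\Theta\times\R$ belonging to our source. All points of the sinks joined to the source satisfy $|\pi_\theta(p)-x|\le W2^{-t}$. By (b), paths of the first kind contribute to \eqref{paths} at most
$$
N^{2k\gamma J}\,W2^{-(1+\epsilon)t}=2^{O(\sqrt t)}2^{-(1+\epsilon)t}\le2^{-t}.
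$$
For paths of the second kind, Step 3 gives
$$
\Lambda_1\cdots\Lambda_J\le N^{\gamma J(\rho+4k\sigma A)}=N^{2\rho\gamma J}\le2^{\beta\gamma t/2}.
$$
Thus $B\le2^{1+\beta\gamma t/2}(m'+2^{-t})$, where $m'$ is the total mass of the sinks joined to the source. Summing over the sources,
$$
\sum_{\rm sources}\alpha B\le2^{1+\beta\gamma t/2}(M_w+2^{-t}).
$$
Together with \eqref{CS}, \eqref{first} and $\gamma t=\sqrt t$, this proves \eqref{goal}.
\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{linear}.}
Fix $\tau$ with $\max\{0,2-s\}<\tau<1$ and a separated vector $\ell_0$. By Lindel\"of's theorem, it is enough to show that the non-covering directions in some neighbourhood of $\ell_0$ have dimension at most $\tau$. Choose coordinates in which $\ell_0\cdot p=\pi_{\theta_0}(p)$ with $\theta_0=(1/2,\dots,1/2)$, and normalize $K$ as in Section 2. Nearby directions are parametrized by $\theta$.

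\medskip
\noindent{\it Step 1. Splitting the digits.}
Choose integers $0<T'<T$ such that
$$
s':=sT'/T>1,\qquad1-\tau<s'':=s-s'<1.
$$
Let $K'$ be the set of sums $\sum\lambda^ja_j$ over the $j$ with $j\bmod T\in\{0,\dots,T'-1\}$, and let $K''$ be the set of sums over the remaining $j$. These are standard Cantor sets with ratio $\lambda^T$ and dimensions $s'$ and $s''$. Their natural measures satisfy $\mu=\mu'*\mu''$, and $\ell_0$ is separated for both.

Put $\beta=(\tau+s''-1)/4$, and take $\sigma$ from Proposition \ref{incidence}. Take $c$ from Corollary \ref{exponents}, applied to $\mu'$, and put
$$
\epsilon=\min\{\beta,\ c\sigma/(n+3)\}.
$$
By Corollary \ref{exponents} and Lemma \ref{tubes}(2), there is a closed ball $\Theta\subset(0,1)^k$ centred at $\theta_0$ such that the following hold with uniform constants, for all $\theta\in\Theta$ and all unit vectors $e\in\R^k$:
\begin{enumerate}
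\item[(i)] $\pi_\theta\mu'$ has exponent $1-\epsilon$;
\item[(ii)] the image of $\mu'$ under $p\mapsto(\pi_\theta(p),e\cdot p')$ has exponent $1+c$;
\item[(iii)] $\pi_\theta\mu''$ has exponent $s''-\beta$.
\end{enumerate}

For $t\ge1$, let $m(t)$ be the least multiple of $T$ with $\lambda^{m(t)}\le2^{-(1-\epsilon)t}$. Let $\mu_{(t)}=\mu'_{(t)}*\mu''_{(t)}$ be the corresponding measures obtained by keeping only the digits $j<m(t)$. We will show that $\pi_\theta\mu_{(t)}$ is well distributed at scale $2^{-t}$, which is much finer than its last digit.

\medskip
\noindent{\it Step 2. The measure $\nu=\mu'_{(t)}$ satisfies hypothesis {\rm(b)}.}
The atoms of $\nu$ lie in a translate $\widetilde K$ of $K'$. Every cube of side $b^{-L}$ has $\nu$-mass at most $C(b2^{-(1-\epsilon)t})^{s'}$.

Fix $\theta\in\Theta$, $x\in\R$ and a $(t,\sigma)$-flat set $Z$. Let $\Sigma=\{p\in\widetilde K:|\pi_\theta(p)-x|\le2^{-t}\}$. A $b$-adic cube of $\R^n$ of level $l<L$ meets boundedly many cylinders of $\widetilde K$ of comparable size. Rescale these cylinders and apply (i). Since a subcylinder that is $b$ times smaller has relative mass comparable to $b^{-s'}$, at most $Cb^{s'-1+\epsilon}$ children of the cube meet $\Sigma$. In the same way, (ii) shows that at most $Cb^{s'-1-c}$ children contain a point $p\in\Sigma$ for which $p'$ satisfies \eqref{captured} at level $l$.

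There are at most $2^L$ choices for the set of levels at which \eqref{captured} holds. So $\{p\in\Sigma:p'\in Z\}$ meets at most $(2C)^Lb^{(s'-1+\epsilon-c\sigma)L}$ cubes of level $L$. As $L=o(t)$, its $\nu$-mass is at most
$$
2^{(-1+(1+s')\epsilon-c\sigma+o(1))t}\le2^{-(1+\epsilon)t}
$$
for large $t$.

\medskip
\noindent{\it Step 3. Control of every fibre.}
Suppose that the non-covering $\theta\in\Theta$, which form a compact set, have dimension greater than $\tau$. By Frostman's lemma they carry a probability measure $\omega$ with exponent $\tau$. We will reach a contradiction by showing that $\omega$-almost every $\theta$ is covering. Define
$$
u_t(\theta)=\|\psi_t*\pi_\theta\mu_{(t)}\|_\infty,\qquad U_t(\theta)=1+\sum_{j=1}^tu_j(\theta).
$$
For $j\le t$, both $\mu_{(t)}$ and $\mu$ are convolutions of $\mu_{(j)}$ with probability measures. Hence
\begin{equation}\label{monotone}
\|\psi_j*\pi_\theta\mu_{(t)}\|_\infty\le u_j,\qquad\|\psi_j*\pi_\theta\mu\|_\infty\le u_j .
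\end{equation}
Fix a positive Schwartz function $\varphi$ with integral $1$ and $\widehat\varphi$ supported in $[-1,1]$. The Littlewood--Paley decomposition and \eqref{monotone} give $\varphi_t*\pi_\theta\mu_{(t)}\le CU_t$. So every interval of length $2^{-t}$ has $\pi_\theta\mu_{(t)}$-mass at most $C2^{-t}U_t$, and
\begin{equation}\label{unsigned}
\|\chi_t*\pi_\theta\mu_{(t)}\|_\infty\le CU_t .
\end{equation}

Let $E_t^\pm$ be the set of $\theta\in\Theta$ for which some $x$ satisfies
$$
\pm\,\psi_t*\pi_\theta\mu_{(t)}(x)>t^{-2}U_t(\theta).
$$
Let $E$ be either of these sets. For $\theta\in E$, let $x(\theta)$ be the first such $x$ in an enumeration of the rationals. Let $\alpha$ be the image of $\omega|_E\times\mu''_{(t)}$ under
$$
(\theta,q)\longmapsto\big(\theta,\ x(\theta)-\pi_\theta(q)\big).
$$
By (iii), an interval of length $2^{1-t}$ has $\pi_\theta\mu''_{(t)}$-mass at most $C2^{-(s''-\beta)(1-\epsilon)t}\le C2^{-(s''-2\beta)t}$. Thus a ball of radius $2^{-t}$ has $\alpha$-mass at most
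$$
C2^{-(\tau+s''-2\beta)t}=C2^{-(1+2\beta)t},
$$
and hypothesis (a) holds for large $t$.

For $f=\psi$ and $f=\chi$, and with $\nu=\mu'_{(t)}$, we have
$$
\iint f_t(\Phi)\,d\alpha\,d\nu=\int_Ef_t*\pi_\theta\mu_{(t)}(x(\theta))\,d\omega(\theta).
$$
Proposition \ref{incidence} and \eqref{unsigned} therefore give
$$
t^{-2}\int_EU_t\,d\omega\le Ct^{-8}\int_EU_t\,d\omega+e^{-t^{1/3}}.
$$
The integral is finite and $U_t\ge1$, so $\omega(E)\le2t^2e^{-t^{1/3}}$ for large $t$. By the Borel--Cantelli lemma, $\omega$-almost every $\theta$ satisfies $u_t\le t^{-2}U_t$ for all large $t$. For such $\theta$ we have $U_t\le(1-t^{-2})^{-1}U_{t-1}$, and hence $\sum_tu_t(\theta)<\infty$.

\medskip
\noindent{\it Step 4. Covering.}
Fix such a $\theta$. By \eqref{monotone}, $\pi_\theta\mu$ has a continuous density $h$. Moreover, $\varphi_t*\pi_\theta\mu_{(t)}\to h$ uniformly. Indeed, each Littlewood--Paley piece converges uniformly, as does the low frequency part, and the $j$-th piece is bounded by $u_j$.

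Choose an open interval $I'$ on which $h\ge h_0>0$. If $(x-t2^{-t},x+t2^{-t})$ contains no atom of $\pi_\theta\mu_{(t)}$, then the bound on the mass of short intervals gives $\varphi_t*\pi_\theta\mu_{(t)}(x)\le CU_t/t$. For large $t$ this is impossible when $x\in I'$. So, with $m=m(t)$, every point of $I'$ is within $t2^{-t}$ of some $\pi_\theta(a_w)$, $w\in\A^m$. Note that $t2^{-t}=o(\lambda^m)$.

Let $I\subset I'$ be a non-degenerate compact interval. For large $t$ and every $x\in I$, the interval $x-\lambda^mI^\circ$ lies in $I'$ and is longer than $2t2^{-t}$. It therefore contains some $\pi_\theta(a_w)$. This is \eqref{cover}, and the proof is complete. \qed

\subsection{Proof of Theorem \ref{main}.}
Take $K_0$ from Lemma \ref{reduction} with $s=\dim K_0>1$. We replace $K$ by a small homothetic copy of $K_0$ close to $p^*$, and let $\mu$ be its natural measure.

Condition (1) in the definition of curvedness says that no unit vector $v$ satisfies both $v\cdot\nabla H(p^*)=0$ and $D^2H(p^*)v=0$. So, if the copy is small enough, each function $v\cdot\nabla H$ is either bounded away from zero on it, or has a nearly constant gradient there whose length is bounded below. The bounds are uniform in $v$. By condition (2), some coordinate of $\mathbf n$ also has a nearly constant non-zero gradient there. Lemma \ref{tubes}(1), applied after rescaling, gives
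$$
\mu\{p:|v\cdot G(p)|\le r\}\le Cr^\kappa,\qquad\mu\{p:|v\wedge\mathbf n(p)|\le r\}\le Cr^\kappa
$$
for all unit vectors $v$ and all $r>0$.

Choose $R$ with $|\A|^2\lambda^{\kappa R}<1$. Apply these bounds with $r=\lambda^{Rm}$ to the directions of the at most $|\A|^{2m}$ vectors $v=a_w-a_{w'}$, where $w\ne w'\in\A^m$. By the Borel--Cantelli lemma there is a set $K^*\subset K$ of full measure such that, for each $p\in K^*$, all large $m$ and all these $v$,
$$
|v\cdot G(p)|\ge\lambda^{Rm}|v|,\qquad|v\wedge\mathbf n(p)|\ge\lambda^{Rm}|v|.
$$
In particular $G(p)$ is separated for every $p\in K^*$.

Fix $\bar p\in K^*$. A uniformly random unit vector $\ell\perp\mathbf n(\bar p)$ satisfies $|\ell\cdot v|\le r|v\wedge\mathbf n(\bar p)|$ with probability at most $Cr$. By the Borel--Cantelli lemma again, some such $\ell$ is separated. The range of $DG(\bar p)^{\mathsf T}$ is $\mathbf n(\bar p)^\perp$, so there is $\zeta\in\R^n$ for which $g=\zeta\cdot G$ has $\nabla g(\bar p)=\ell$.

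Fix $\beta'$ with $\max\{0,2-s\}<\beta'<1$. By Corollary \ref{exponents} and Lemma \ref{tubes}(2), the image under $g$ of the restriction of $\mu$ to a small cylinder containing $\bar p$ has exponent $\beta'$. Hence
$$
\dim G(K^*)\ge\dim g(K^*)\ge\beta'>\max\{0,2-s\}.
$$
All directions in $G(K^*)$ are separated. By Theorem \ref{linear}, there is therefore $p_1\in K^*$ for which $\nabla H(p_1)$ is covering.

Normalize $K$ as in Section 2, and take $I$ and $\eta$ from Lemma \ref{blender} for the vector $\nabla H(p_1)$. Choose a cylinder $K_w\ni p_1$, of level $j$, so small that $|\nabla H-\nabla H(p_1)|\le\eta/2$ on $a_w+\lambda^j\Q$. If $\widetilde H$ is close enough to $H$ in $C^1$, the lemma applies to $y\mapsto\lambda^{-j}\widetilde H(a_w+\lambda^jy)$ and gives
$$
\widetilde H(K_w)\supset\widetilde H(a_w)+\lambda^jI .
$$
These intervals contain a common open interval once $|\widetilde H(a_w)-H(a_w)|<\lambda^j|I|/4$. \qed

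\section{Applications}

\subsection{Products and powers.}
\begin{proof}[Proof of Corollary \ref{cor-prod}]
By Lemma \ref{reduction}, $F$ contains a standard Cantor set $F_0\subset\R\setminus\{0\}$ with $\dim F_0>1/m$. Then $K=F_0^m$ is a standard Cantor set in $\R^m$ of dimension greater than $1$. The gradients of the three functions are parallel to
$$
(x_1^{-1},\dots,x_m^{-1}),\qquad(x_1^{d-1},\dots,x_m^{d-1}),\qquad(y,-x).
$$
Off the coordinate hyperplanes, each of these vector fields is a local diffeomorphism and is homogeneous of non-zero degree. So the Gauss map has rank $m-1$ and its kernel is radial. The functions are curved at every point of $K$, and Theorem \ref{main} applies.
\end{proof}

The same proof works for different self-similar sets $F_1,\dots,F_m\subset\R$, each with more than one point, if $\sum\dim F_i>1$ and all their contraction ratios are powers of one number. Indeed, their standard subsets then have a common ratio after iteration.

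\subsection{Pinned distance sets.}
\begin{proof}[Proof of Corollary \ref{cor-dist}]
The affine hull $V$ of $K$ has dimension at least $2$, and $K$ is self-similar in $V$ with finite rotation group. Let $\bar q$ be the orthogonal projection of $q$ to $V$. On $V$ we have $|p-q|^2=|p-\bar q|^2+|q-\bar q|^2$. This function is curved at every $p\ne\bar q$, with $\mathbf n(p)$ parallel to $p-\bar q$. Apply Theorem \ref{main} in $V$ and take square roots.
\end{proof}

By the robustness in Theorem \ref{main}, one interval lies in $\Delta_{q'}(K)$ for all $q'$ near $q$.

\subsection{Sums.}
\begin{corollary}\label{cor-sum}
Let $F\subset\R$ be self-similar with $\dim F>1/2$. There is a closed set $E\subset\R$ with $\dim E\le2-2\dim F$ such that, for every $\alpha\notin E$, the sets $F+\alpha'F$ contain a common interval for all $\alpha'$ near $\alpha$. If $\dim F>2/3$, then $F+f(F)$ has interior for every $C^2$ function $f$ such that $f''$ is non-zero at some point of $F$.
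\end{corollary}

\begin{proof}
Let $F_0\subset F$ be standard with $\dim F_0>1/2$, and let $E(F_0)$ be the closed set of $\alpha$ for which $(1,\alpha)$ is not covering for $F_0\times F_0$. If $(1,\alpha)$ is not separated then, for every $R$, its direction lies within $\lambda^{Rm}$ of one of $C^m$ given directions for infinitely many $m$. Such $\alpha$ form a set of dimension zero. So $\dim E(F_0)\le2-2\dim F_0$ by Theorem \ref{linear}. Let $E$ be the intersection of the sets $E(F_0)$ over all such $F_0$, and apply Lemma \ref{blender}.

For the last claim, choose $F_0$ with $\dim F_0>2/3$ in an interval where $f''\ne0$. Then $\dim f'(F_0)=\dim F_0>\dim E(F_0)$. So the gradient of $x+f(y)$ is covering at some point of $F_0\times F_0$, and we conclude as in the proof of Theorem \ref{main}.
\end{proof}

\begin{remark}
Two cases of {\bf (Qu)} are not settled here. The first is that of infinite rotation groups, together with products such as $C_a\times C_{a'}$ with $\log a/\log a'$ irrational. There the direction changes under magnification, so one covering direction is not enough. The second is that of functions such as $x+f(y)$, which fail condition (2). For these, Corollary \ref{cor-sum} reaches $\dim F>2/3$ and not $\dim F>1/2$. The gap for $F+f(F)$ would close if the bound $2-s$ in Theorem \ref{linear} could be replaced by $0$.
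\end{remark}

\begin{thebibliography}{99}

\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.

\bibitem{ART} J. Athreya, B. Reznick and J. Tyson, \emph{Cantor set arithmetic}, Amer. Math. Monthly \textbf{126} (2019).

\bibitem{BY} A. Banaji and H. Yu, \emph{Fourier transform of nonlinear images of self-similar measures: quantitative aspects}, arXiv:2503.07508.

\bibitem{Bar} B. B\'ar\'any, \emph{On some non-linear projections of self-similar sets in $\R^3$}, Fund. Math. \textbf{237} (2017).

\bibitem{BD} C. Bonatti and L. D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. \textbf{143} (1996).

\bibitem{BFOP} T. Borges, B. Foster, Y. Ou and E. Palsson, \emph{Nonempty interior of pinned distance and tree sets}, preprint (2025).

\bibitem{CSWZ} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.

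\bibitem{CS} E. Corso and P. Shmerkin, \emph{Dynamical self-similarity, $L^q$-dimensions and Furstenberg slicing in $\R^d$}, arXiv:2409.04608.

\bibitem{DJ} S. Dyatlov and L. Jin, \emph{Dolgopyat's method and the fractal uncertainty principle}, Anal. PDE \textbf{11} (2018).

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. \textbf{175} (2012).

\bibitem{JS} X. Jin and T. Sahlsten, \emph{Absolute continuity of projections and dimension conservation for self-similar sets and measures}, arXiv:2609.29301.

\bibitem{JL} Y. Jung and C.-K. Lai, \emph{Interior of certain sums and continuous images of very thin Cantor sets}, arXiv:2410.01267.

\bibitem{Kh} O. Khalil, \emph{Exponential mixing via additive combinatorics}, arXiv:2305.00527.

\bibitem{Liu} B. Liu, \emph{Lebesgue measure of distance sets with regular pins and multi-scale Mizohata--Takeuchi-type estimates}, arXiv:2603.15328.

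\bibitem{MS} P. Mattila and P. Sj\"olin, \emph{Regularity of distance measures and sets}, Math. Nachr. \textbf{204} (1999).

\bibitem{MY} C. G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. \textbf{154} (2001).

\bibitem{OAI} OpenAI, \emph{The Falconer distance conjecture in all dimensions}, preprint (2026), github.com/openai/math.

\bibitem{O} T. Orponen, \emph{On the distance sets of self-similar sets}, Nonlinearity \textbf{25} (2012).

\bibitem{PSc} Y. Peres and W. Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. \textbf{102} (2000).

\bibitem{PSh} Y. Peres and P. Shmerkin, \emph{Resonance between Cantor sets}, Ergodic Theory Dynam. Systems \textbf{29} (2009).

\bibitem{Sh} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. \textbf{189} (2019).

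\bibitem{SS} P. Shmerkin and B. Solomyak, \emph{Absolute continuity of self-similar measures, their projections and convolutions}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem{ST} K. Simon and K. Taylor, \emph{Interior of sums of planar sets and curves}, Math. Proc. Cambridge Philos. Soc. \textbf{168} (2020).

\bibitem{So} B. Solomyak, \emph{On the measure of arithmetic sums of Cantor sets}, Indag. Math. \textbf{8} (1997).

\end{thebibliography}

\end{document}
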